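# Entropy of eigenfunctions on hyperbolic polygons and conical surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the eigenfunctions of the Laplacian on a compact hyperbolic surface with conical points of arbitrary angles, and in particular on an arbitrary hyperbolic polygon. We show that, in spite of diffraction, every semiclassical measure has entropy at least $1/2$. This excludes complete concentration on periodic orbits or on segments joining the vertices. The proof uses the joint defect measure of the eigenfunction and of a logarithmic companion, and needs propagation over bounded times only.

## 1. Introduction

This work concerns the high-frequency solutions of
$$-\Delta u_n=\left(k_n^2+\tfrac14\right)u_n,\qquad \|u_n\|_{L^2}=1,\qquad k_n\to+\infty, \tag{1}$$
on a compact surface $X$ of curvature $-1$ with finitely many conical points, which we call *poles*. The main example is the double of a hyperbolic polygon. The limiting distribution of $u_n$ in phase space is a semiclassical measure $\mu$, and we ask how concentrated it can be.

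When there is no pole, N. Anantharaman [1] proved that $\mu$ has positive Kolmogorov–Sinai entropy. With S. Nonnenmacher [2] she obtained
$$h_{KS}(\mu)\ge \tfrac12, \tag{2}$$
which is half the entropy of the Liouville measure. Variable curvature is treated in [3], [17]. S. Dyatlov and L. Jin [9] showed that $\mu$ has full support. We refer to [7] for surfaces with cusps and to [16] for a recent survey.

If all the cone angles have the form $2\pi/m$, then $X$ is covered by a smooth surface and (2) follows. Any other angle diffracts: a wave that reaches the pole is sent in all directions [6], [15]. The proofs just quoted use smooth semiclassical propagation for times of order $\log k_n$, and no longer apply.

The published results on such singularities are of a different nature. Quantum ergodicity for billiards [21] concerns a subsequence of density one. In a Euclidean polygon, eigenfunctions keep some mass near the vertices [11]. The resolvent estimates of [4] assume non-trapping and exclude three aligned poles. For point perturbations of the Laplacian, the invariance of $\mu$ is studied in [20]. To my knowledge it was open, even for a general hyperbolic triangle, whether eigenfunctions can concentrate on a single periodic orbit.

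We prove (2) with no condition on the angles or on the positions of the poles. Let $X_0$ be the complement of the poles, and $\mathcal R\subset S^*X_0$ the set of vectors whose geodesic never meets a pole. A *one-sided cycle* is a closed chain of segments joining poles which makes the angle $\pi$ at each pole, always on the same side. Precise definitions are given in Section 2.

**Theorem 1.** *Let $\mu$ be a semiclassical measure of a sequence (1). Then $\mu$ is a probability measure on $S^*X_0$. Outside $\mathcal R$ it is a countable sum of multiples of arclength on one-sided cycles. Its restriction to $\mathcal R$ is invariant under the geodesic flow, and*
$$h_{KS}(\mu|_{\mathcal R})\ge\tfrac12 .$$

The entropy is not normalized, so the theorem implies $\mu(\mathcal R)>0$.

Our treatment of the poles comes from T. Duyckaerts' work on potentials with several inverse-square singularities [8]. He studies a defect measure carried by the segments joining the poles. The small spherical harmonics at a pole cannot concentrate on rays, so they disappear. The large ones satisfy a balance law, obtained from a first-order operator whose commutator with the singularity is explicit. Both steps are used here (Proposition 3.3 and Lemma 3.8), with dilations in place of translations. Defect measures near corners were used earlier by N. Burq [5].

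These arguments give errors $o(1)$ over bounded times, so we need a proof of (2) that tolerates such errors. Locally, $u_n$ is the Poisson transform of a function $g$ on the circle. We glue the Poisson transforms of the functions $g\log|g|$ into an approximate solution of (1). Its defect gives a function $F\in L^2(\mu)$ with mean zero, and we estimate the mean of $F$ on $\mathcal R$ and on its complement separately. The gluing relies on the commutator theorem of Rochberg and Weiss [18]. Obtaining entropy by differentiating an interpolation inequality goes back to Hirschman [12] and is also central in [2].

Section 2 contains the definitions and tools. Theorem 1 is proved in Section 3. Section 4 gives the version for polygons.

## 2. Definitions and hypotheses

Let $X$ be a compact oriented surface without boundary and $\mathcal P\subset X$ a finite set. The metric on $X_0=X\setminus\mathcal P$ has curvature $-1$, and near $p\in\mathcal P$ it is
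$$dr^2+\sinh^2r\,d\varphi^2,\qquad \varphi\in\mathbb T_p=\mathbb R/\alpha_p\mathbb Z,\quad \alpha_p>0. \tag{3}$$
The Laplacian is the Friedrichs extension, with form domain $H^1(X)$.

The geodesic flow $\phi_t$ on $S^*X_0$ is defined until a pole is reached. A *diagonal* $\sigma$ is an oriented geodesic segment from a pole $p$ to a pole $q$, with no pole in its interior. We write $\ell_\sigma$ for its length. It leaves $p$ along the ray $\varphi=\varphi_\sigma$ and reaches $q$ along the ray $\varphi=\varphi'_\sigma$. A one-sided cycle is a finite cyclic sequence of diagonals in which the successor of $\sigma$ leaves $q$ in the direction $\varphi'_\sigma\pm\pi$, with the same sign throughout.

For a finite invariant measure $\mu$ on $\mathcal R$ and a finite partition $\mathcal Q$, put $\mathcal H_t=-\sum\mu(Q)\log\mu(Q)$, the sum being over the atoms of $\bigvee_{0\le j<t}\phi_{-j}\mathcal Q$. Then $h(\mu,\mathcal Q)=\lim \mathcal H_t/t$ and $h_{KS}(\mu)=\sup_{\mathcal Q}h(\mu,\mathcal Q)$. Both are additive in $\mu$.

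We may add to $\mathcal P$ finitely many points of angle $2\pi$. This does not change $\Delta$, and the theorem for the larger set implies the theorem for the smaller one. We can therefore assume:

- the balls $B(p,R_p)$, $p\in\mathcal P$, cover $X$, and (3) holds on $B(p,4R_p)$;
- $\mathcal P$ is the vertex set of a geodesic triangulation.

The *itinerary* of a segment is the list of triangles and edges that it crosses. A segment of length one crosses a bounded number of edges, because its polar angle near a vertex varies by less than $\pi$. From now on $\mathcal Q$ is the partition of $\mathcal R$ by the itinerary during $[0,1]$, and $N\ge2$ is a bound for its cardinality. The diagonals form a countable set, and their lengths are bounded below.

**Conventions.** We omit the index $n$ and write $h=1/k$, $\lambda=k^2+1/4$. Limits are taken along a fixed free ultrafilter, so every bounded numerical sequence converges. Unless otherwise indicated, norms and the symbols $O$, $o$ refer to $L^2$.

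We use the semiclassical calculus of [22]. A function $a$ on the unit cotangent bundle is extended homogeneously and cut off near $|\xi|=1$ before being quantized. Thus $\int a\,d\mu=\lim\langle\operatorname{Op}(a)u,u\rangle$ for $a\in C_c^\infty(S^*X_0)$. On a circle or a line, $\operatorname{Op}(\beta)=\beta(\theta,hD_\theta)$ is the left quantization, and $\Pi_+$, $\Pi_-$ are the projections on nonnegative and negative frequencies.

Two classical results will be used, for $1<s<\infty$.

- The projections $\Pi_\pm$ are bounded on $L^s$ (M. Riesz). They are also bounded on $L^s(\mathbb R,|y|^a dy)$ if $-1<a<s-1$ (Hardy–Littlewood). See [10].
- The supremum of the partial sums of a Fourier series is bounded on $L^s$ (Carleson–Hunt [13]).

By summation by parts, the second one gives, for compactly supported $\beta$,
$$\|\operatorname{Op}(\beta)\|_{L^s\to L^s}\le C_s\sup_\theta\int|\partial_\eta\beta(\theta,\eta)|\,d\eta. \tag{4}$$

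**The Poisson transform.** Let $\mathbb H$ be the hyperbolic plane, with polar coordinates $x=(r,\varphi)$ and boundary $\mathbb T=\mathbb R/2\pi\mathbb Z$. Put
$$\mathsf d(r,\theta)=\cosh r-\sinh r\cos\theta,\qquad b_\theta(x)=-\log\mathsf d(r,\theta-\varphi),$$
$$Eg(x)=\sqrt{\tfrac k{2\pi}}\int_{\mathbb T}e^{(\frac12+ik)b_\theta(x)}g(\theta)\,d\theta .$$
Then $(\Delta+\lambda)Eg=0$.

The unit vector at $x$ pointing to $\theta$ is given the coordinates $(\theta,\eta,b)$, where $b=b_\theta(x)$ and $\eta=\eta_x(\theta):=-\partial_\theta b_\theta(x)$. The flow is translation in $b$, so $(\theta,\eta)$ labels oriented geodesics. A point $x$ lies to the left of $(\theta,\eta)$ if and only if $\eta>\eta_x(\theta)$. A direct isometry $\gamma$ acts by
$$(\theta,\eta,b)\mapsto\Big(\gamma\theta,\ \frac{\eta+\gamma''/\gamma'}{\gamma'},\ b-\log\gamma'\Big). \tag{5}$$
We write $Ia=\int a\,db$ and $U_\gamma g=(\gamma')^{\frac12-ik}\,g\circ\gamma$.

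**Lemma 2.1.** *The operator $E$ is bounded from $L^2$ to $L^2_{\rm loc}$, uniformly in $k$. For compactly supported symbols,*
$$E^*\operatorname{Op}(a)E=\operatorname{Op}(Ia)+O(h),\qquad U_\gamma\operatorname{Op}(\beta)U_\gamma^*=\operatorname{Op}(\beta\circ\gamma)+O(h).$$
*Moreover $(Eg)\circ\gamma=EU_\gamma g$.*

*Proof.* The operator $\operatorname{Op}(a)$ multiplies $e^{(1/2+ik)b_\theta}$ by a symbol $a(x,db_\theta)+O(h)$. The kernel of $E^*\operatorname{Op}(a)E$ is thus an integral in $x$ with phase $b_{\theta'}-b_\theta$, which is non-stationary if $\theta\neq\theta'$. Near the diagonal, the phase is $(\theta-\theta')(\eta_x(\theta)+O(\theta-\theta'))$, and $e^{b}dx=d\eta\,db$. A change of variables gives the first formula, and also the boundedness if $a=a(x)$. The other two formulas follow from (5). ∎

**Lemma 2.2.** *Suppose that $(\Delta+\lambda)v=2ikw$ and $(\Delta+\lambda)u'=0$ near the projection of the support of $\tilde a=\int_0^ta_\tau\,d\tau$, where $a\ge0$ and $a_\tau=a\circ\phi_{-\tau}$. Then, with local norms,*
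$$\langle\operatorname{Op}(a_t)v,u'\rangle-\langle\operatorname{Op}(a)v,u'\rangle=\langle\operatorname{Op}(\tilde a)w,u'\rangle+O(h)\|v\|\|u'\|. \tag{6}$$

*Proof.* Expand $\langle(\Delta+\lambda)\operatorname{Op}(\tilde a)v,u'\rangle=0$. On $|\xi|=1$, the symbol of $(2ik)^{-1}[\Delta,\operatorname{Op}(\tilde a)]$ is $a-a_t$. A symbol vanishing on $|\xi|=1$ contributes only to the remainder, since $u'$ is a solution. ∎

Here is a first use of (6). Develop a tube of trajectories in $\mathbb H$. Suppose that $u=Eg+O(h)$ near its start and that $u\circ\gamma=Eg'+O(h)$ near its end. Taking $v=u$ and $u'=E\psi$, with $\psi$ arbitrary, we get
$$\operatorname{Op}(Ia\circ\gamma)g'=U_\gamma\operatorname{Op}(Ia)g+O(h). \tag{7}$$

**The logarithmic bracket.** The functions below live on finite unions of circles and lines, and belong to $L^{4/3}\cap L^4$. A family of operators is *admissible* if it is uniformly bounded on $L^{4/3}$ and on $L^4$. A sequence is *tempered* if it is bounded in $L^2$ and is $O(h^{-C})$ in $L^{4/3}\cap L^4$. Put
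$$\Omega g=g\log|g|,\qquad [T](g,g')=\langle Tg,\Omega g'\rangle-\langle T\Omega g,g'\rangle .$$
Up to normalization, $\Omega$ is the Kalton–Peck map [14], and (b) below is the theorem of [18].

**Lemma 2.3.** *Let $T,A,B$ be admissible, and let $g,g'$ be bounded in $L^2$.*

(a) $|[T](g,g')|\le C(\|T\|\|g\|\|g'\|)^{1/2}$.

(b) $\Omega Tg-T\Omega g=O(1)$.

(c) *Changing $g$ or $g'$ by $o(1)$ changes $[T](g,g')$ by $o(1)$.*

(d) *If $Ag=o(1)$ and $Bg'=o(1)$, then $[B^*A](g,g')=o(1)$.*

(e) *If $g,g'$ are tempered, then $\Omega g=O(h^{-1/4})$. If also $g-g'=O(h)$, then $\Omega g-\Omega g'=o(1)$.*

*Proof.* For (a) we may take $g,g'$ simple. The function $G(z)=\int T(g|g|^{-z})\,\overline{g'}|g'|^z$ is entire, and $G'(0)=[T](g,g')$. By Hölder's inequality,
$$|G(z)|\le\|T\|_{L^s\to L^s}\|g\|^{1-\operatorname{Re}z}\|g'\|^{1+\operatorname{Re}z},\qquad s=\frac2{1-\operatorname{Re}z}. \tag{8}$$
For $|z|\le1/4$, interpolation gives $\|T\|_{L^s\to L^s}\le C\|T\|^{1/2}$. Cauchy's estimate proves (a).

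Assertions (b) and (d) follow from (a) and the identities
$$\langle\Omega Tg-T\Omega g,g'\rangle=[T](g,g')-[1](Tg,g'),$$
$$[B^*A](g,g')=[B^*](Ag,g')+[A](g,Bg')-[1](Ag,Bg').$$
For complex numbers, $|\Omega(a+b)-\Omega a-\Omega b|\le C|ab|^{1/2}$: by homogeneity it suffices to check this when $|b|\le|a|=1$. Together with (a), this gives (c). For (e), use the same inequality, the bound $|\Omega a|\le C_\epsilon(|a|^{1-\epsilon}+|a|^{1+\epsilon})$ with $\epsilon$ small, and Hölder's inequality. ∎

## 3. Proof of Theorem 1

### 3.1. The measure and its structure away from the poles

**Proposition 3.1.** *The measure $\mu$ is a probability, and it is preserved by the flow as long as the flow is defined. Outside $\mathcal R$ it is carried by the diagonals. On a diagonal $\sigma$ it equals $m_\sigma\,dt$, and $\sum m_\sigma\ell_\sigma=1-\mu(\mathcal R)$.*

*Proof.* Invariance follows from (6). Near a pole, the field $Y=\sinh r\,\partial_r$ satisfies
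$$\operatorname{div}\big(2\operatorname{Re}(Y\bar u\,\nabla u)-|\nabla u|^2Y+\lambda|u|^2Y\big)=2\lambda\cosh r\,|u|^2 .$$
Integrate against a cutoff in $r/\epsilon$. The pole contributes nothing, since $u\in H^1$ and $|Y|=O(r)$. We get
$$\int_{r<\epsilon}|u|^2\le C\int_{\epsilon<r<2\epsilon}\big(|u|^2+|h\nabla u|^2\big).$$
The limit of the right side is at most $2C\mu(\epsilon\le r\le2\epsilon)$, which tends to $0$ with $\epsilon$. So no mass is lost at the poles.

Consider the vectors that left a pole between $j$ and $j+1$ units of time ago and never meet a pole again. These sets are disjoint and have the same measure, so they are null. The same holds with time reversed. Finally, invariance gives the form of $\mu$ on each diagonal. ∎

### 3.2. Harmonics near a pole and elimination of the small ones

Fix a pole $p$ and write $R=R_p$. Let $\Gamma$ be the Sommerfeld contour going from $-\frac\pi2+i\infty$ down to $-\frac\pi2$, then to $\frac{3\pi}2$, then up to $\frac{3\pi}2+i\infty$. On the vertical parts, $\mathsf d=\cosh r-i\sinh r\sinh(\operatorname{Im}\theta)$. So $\operatorname{Re}\mathsf d>0$ and $\arg\mathsf d\le0$ on $\Gamma$. For $\nu\ge0$, define
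$$J_\nu(r)=\sqrt{\tfrac k{2\pi}}\int_\Gamma\mathsf d(r,\theta)^{-\frac12-ik}e^{i\nu\theta}\,d\theta .$$
Two integrations by parts show that $J_\nu(r)e^{\pm i\nu\varphi}$ solves the equation in (1). The function $J_\nu$ is bounded as $r\to0$: this is clear if $\nu>0$, and the vertical parts cancel if $\nu=0$. It is therefore a multiple of the radial solution of finite energy.

For $f=\sum\hat f(\nu)e^{i\nu\theta}\in L^2(\mathbb T_p)$, where $\nu\in(2\pi/\alpha_p)\mathbb Z$, put
$$E_pf=\sum_{|h\nu|\le\sinh2R}\hat f(\nu)J_{|\nu|}(r)e^{i\nu\varphi},\qquad \mathsf Sf(\theta)=\Pi_+f(\theta+\pi)+\Pi_-f(\theta-\pi).$$
Let $\Lambda$ be the projection on the frequencies $|h\nu|\le\sinh 2R$.

**Lemma 3.2.** (a) *Fix $r_0>0$. Develop the sector $r_0\le r\le4R$, $|\varphi-\varphi_0|<\pi/8$, sending $p$ to the origin and $\varphi_0$ to $0$. On this sector,*
$$E_pf=E\mathsf Tf+O(h^\infty)\|f\|,$$
*where $\mathsf T$ is admissible and, for $\theta$ near $0$,*
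$$\mathsf Tf(\theta)=\Lambda f(\varphi_0+\theta),\qquad\mathsf Tf(\pi+\theta)=\mathsf S\Lambda f(\varphi_0+\theta). \tag{9}$$

(b) *There is a tempered sequence $f_p=\Lambda f_p$ such that $u=E_pf_p+O(h^\infty)$ on $B(p,R)$.*

*Proof.* (a) Let $\chi\in C_c^\infty((-\frac\pi3,\frac{4\pi}3))$ be equal to $1$ on $[-\frac\pi4,\frac{5\pi}4]$. The phase in $J_\nu$ is $\Psi=-\log\mathsf d+h\nu\theta$, and
$$\Psi'=h\nu-\sinh r\sin\theta/\mathsf d .$$
On the real part of $\Gamma$ away from $[0,\pi]$, we have $\Psi'\ge c>0$. On the vertical parts, $\Psi'-h\nu$ has positive real part and modulus at least $\tanh r$. Also $|e^{ik\Psi}|\le1$ on $\Gamma$.

We integrate by parts along $\Gamma$. The corners give no boundary term, because the integrand is holomorphic near them. Hence
$$J_\nu(r)=\sqrt{\tfrac k{2\pi}}\int_{\mathbb R}\chi(\theta)\,\mathsf d^{-\frac12-ik}e^{i\nu\theta}d\theta+O(h^\infty), \tag{10}$$
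uniformly in $\nu\ge 0$. The same holds with $\chi$ translated by at most $\pi/8$. Since $\mathsf d$ is even, (a) holds with $\mathsf Tf$ the $2\pi$-periodization of
$$\chi(\theta)\,\Pi_+\Lambda f(\varphi_0+\theta)+\chi(-\theta)\,\Pi_-\Lambda f(\varphi_0+\theta).$$
This operator is admissible by Riesz's theorem.

(b) If $h\nu\le\sinh2R$ and $3R\le r\le4R$, the phase in (10) has exactly two critical points, both nondegenerate. The critical values have $r$-derivatives $\pm(1-h^2\nu^2/\sinh^2r)^{1/2}$. Stationary phase then gives $\int_{3R}^{4R}|J_\nu|^2dr\ge c$. So the harmonics of $u$ with $|h\nu|\le\sinh2R$ sum to $E_pf_p$, with $\|f_p\|=O(1)$ and $\|f_p\|_\infty=O(k^{1/2})$.

Let $u^\sharp$ be the sum of the other harmonics. For a radial cutoff $\psi$ supported in $r\le3R/2$,
$$ck^2\|\psi u^\sharp\|^2\le\|\nabla(\psi u^\sharp)\|^2-\lambda\|\psi u^\sharp\|^2=\|\psi'u^\sharp\|^2 .$$
Iterating, we find $u^\sharp=O(h^\infty)$ on $B(p,R)$. ∎

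By (9), $f_p$ describes the wave leaving $p$, and $\mathsf Sf_p$ describes the wave arriving at $p$.

**Proposition 3.3.** *On $\{\eta=0\}$, the semiclassical measure of $f_p$ is $\sum m_\sigma\delta_{\varphi_\sigma}$, summed over the diagonals leaving $p$. That of $\mathsf Sf_p$ is $\sum m_\sigma\delta_{\varphi'_\sigma}$, summed over the diagonals reaching $p$. Moreover $f_p\rightharpoonup0$ in $L^2$.*

*Proof.* Let $\kappa$ be the measure of $f_p$. By (9) and Lemma 2.1, $\mu=\kappa\otimes dt$ near the rays leaving $p$. Proposition 3.1 gives the first assertion, and the second is proved in the same way.

If $f$ is the weak limit of $f_p$, then $\kappa$ is the sum of the measure of $f_p-f$ and of $|f|^2d\theta\otimes\delta_{\eta=0}$. The last measure has no atom, whereas $\kappa$ is purely atomic on $\{\eta=0\}$. So $f=0$. ∎

### 3.3. The logarithmic companion

Choose a partition of unity $(\psi_p)$, with $\psi_p$ supported in $B(p,R_p)$ and equal to $1$ near $p$. Put
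$$v_p=E_p\Omega f_p,\qquad v=\sum_p\psi_pv_p,\qquad w=\frac1{2ik}(\Delta+\lambda)v .$$
Then $v$ is in the domain of $\Delta$, and $w$ vanishes near the poles. Away from the poles, $v=O(h^{-1/4})$.

**Proposition 3.4.** (a) *Every point of $X_0$ has a neighbourhood $W$, identified isometrically with an open subset of $\mathbb H$, on which*
$$u=Eg+O(h),\qquad v=E\Omega g+O(1),$$
*for a tempered sequence of smooth functions $g$. We call $(W,g)$ a chart.*

(b) *The sequence $w$ is bounded in $L^2$. There is a real function $F\in L^2(\mu)$ such that*
$$\lim\operatorname{Re}\langle\operatorname{Op}(a)w,u\rangle=\int aF\,d\mu\quad(a\text{ real}),\qquad\int F\,d\mu=0. \tag{11}$$

*Proof.* Work near a point of $X_0$ in the support of $\psi_p$. By Lemmas 3.2 and 2.1, there is an admissible $T$ such that $u=ETf_p+O(h)$ and $v_p=ET\Omega f_p+O(h)$ on a small $W$. With $g_p=Tf_p$, Lemma 2.3(b) gives $v_p=E\Omega g_p+O(1)$.

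Let $q$ be another such pole. Take real cutoffs $\chi_1,\chi_2\in C_c^\infty(W)$ with $\chi_2=1$ near the support of $\chi_1$, and put $A=\operatorname{Op}(I\chi_2^2)$. Since $E(g_p-g_q)=O(h)$ on $W$, we have $Ag_p-Ag_q=O(h)$. By Lemma 2.3(b) and (e), $A(\Omega g_p-\Omega g_q)=O(1)$. Now $I\chi_1^2\le C(I\chi_2^2)^2$. So Lemma 2.1 and the sharp Gårding inequality give $\chi_1E(\Omega g_p-\Omega g_q)=O(1)$. Thus $v_p-v_q=O(1)$ locally, and (a) follows.

Since $v_p-v_q$ is an exact solution, $h\nabla(v_p-v_q)$ is also locally bounded. Hence
$$w=(2ik)^{-1}\sum_p[\Delta,\psi_p](v_p-v_q)=O(1).$$
The limit in (11) is then at most $C\|a\|_{L^2(\mu)}$, which defines $F$. Finally $\langle w,u\rangle=0$, because $\Delta$ is self-adjoint. So $F$ has mean zero. ∎

### 3.4. Contribution of the complete geodesics

**Proposition 3.5.** $\displaystyle\int_{\mathcal R}F\,d\mu\le h(\mu|_{\mathcal R},\mathcal Q)-\tfrac12\mu(\mathcal R)$.

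*Proof.* Fix $\delta\in(0,\frac12)$, then a large integer $t$. Constants $C$ depend on neither of them, and constants $C_\delta$ do not depend on $t$. The limit in $n$ is always taken first.

*Step 1: the symbols.* A complete geodesic meets the edges at a discrete set of times, so $\mu|_{\mathcal R}$ gives no mass to the vectors based on the edges. We can thus choose finitely many smooth functions $\chi_i\ge0$ such that
$$\sum\chi_i\le1,\qquad\Big\|\sum\chi_i-1_{\mathcal R}\Big\|_{L^1(\mu)}\le\delta,$$
each compactly supported above a chart $(W_i,g_i)$ contained in an open triangle.

There are at most $N^t$ itineraries of vectors of $\mathcal R$ during $[0,t]$. Keep those of measure at least $N^{-2t}$. The others have total measure at most $N^{-t}$. A *word* $\omega$ consists of a kept itinerary, whose measure we call $\pi_\omega$, and of indices $i,j$ such that $W_i$ lies in its first triangle and $W_j$ in its last. Develop this chain of triangles in $\mathbb H$, starting from the chart $W_i$. Then $W_j$ is placed by an isometry $\gamma_\omega$.

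A geodesic runs through the chain if and only if, for every edge crossed, the left endpoint lies on its left and the right endpoint on its right. These are finitely many inequalities $\pm(\eta-\eta_x(\theta))>0$. Approximate the indicator of each one by a smooth monotone function of $\eta-\eta_x(\theta)$, with values in $[0,1]$ and supported where the inequality holds. Let $\zeta_\omega$ be the product of these functions, and put
$$a_\omega=\chi_i\cdot(\chi_j\circ\gamma_\omega^{-1}\circ\phi_t)\cdot\zeta_\omega,\qquad a=\sum_\omega a_\omega .$$
Different itineraries give disjoint supports. Therefore
$$\sum_{i(\omega)=i}a_\omega\le\chi_i,\qquad\sum_{j(\omega)=j}a_\omega\circ\phi_{-t}\le\chi_j . \tag{12}$$
If the approximations are good enough, $\|a_\tau-1_{\mathcal R}\|_{L^1(\mu)}\le C\delta$ for $0\le\tau\le t$. By (6), (11) and the Cauchy–Schwarz inequality,
$$\lim\operatorname{Re}\langle\operatorname{Op}(a_t-a)v,u\rangle=t\int_{\mathcal R}F\,d\mu+O(t\sqrt\delta). \tag{13}$$

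*Step 2: the operators.* Regard $g=(g_i)$ as a function on a union of circles. Let $T_\omega=U_{\gamma_\omega}\operatorname{Op}(Ia_\omega)$, acting from the $i$-th circle to the $j$-th, and let $T=\sum T_\omega$. By (7),
$$T_\omega g_i=\operatorname{Op}(Ia_\omega\circ\gamma_\omega)g_j+O(h),\qquad T_\omega^*g_j=\operatorname{Op}(Ia_\omega)g_i+O(h).$$
In (13), replace $v$ by $E\Omega g_i$ in each chart. By (12) this costs at most $C_\delta$. Lemma 2.1 then gives
$$t\int_{\mathcal R}F\,d\mu\le\lim\operatorname{Re}[T](g,g)+Ct\sqrt\delta+C_\delta. \tag{14}$$

By (5), $e^t\gamma_\omega'$ lies between $C_\delta^{-1}$ and $C_\delta$ on the support of $Ia_\omega\circ\gamma_\omega$. So the first two factors of $a_\omega$ have $\eta$-derivative at most $C_\delta$. For fixed $\theta$, the factor $\zeta_\omega$ is the product of an increasing and a decreasing function of $\eta$. Its variation is at most $2$, however many poles lie close to the trajectory. By (4) and a change of variables,
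$$\|T_\omega\|_{L^s\to L^s}\le C_{\delta,s}\,e^{-t(\frac12-\frac1s)},\qquad1<s<\infty. \tag{15}$$

*Step 3: normalization.* Let $c_i=(I\chi_i+\delta')^{1/2}$, and put
$$\mathsf C=\bigoplus\operatorname{Op}(c_i),\quad \mathsf C'=\bigoplus\operatorname{Op}(1/c_i),\quad \tilde g=\mathsf Cg,\quad \tilde T(z)=\sum_\omega\pi_\omega^z\,\mathsf C'T_\omega\mathsf C'.$$
The operators $\mathsf C,\mathsf C'$ have norm at most $C_\delta$ on every $L^s$. We fix $\delta'>0$, depending only on $\delta$, so that $\lim\|\tilde g\|^2\le\mu(\mathcal R)+2\delta$.

Up to $O(h)$, $\operatorname{Op}(Ia_\omega)$ is a nonnegative operator. So, for bounded $\psi,\psi'$,
$$2|\langle T_\omega\psi,\psi'\rangle|\le\operatorname{Re}\langle\operatorname{Op}(Ia_\omega)\psi_i,\psi_i\rangle+\operatorname{Re}\langle\operatorname{Op}(Ia_\omega\circ\gamma_\omega)\psi'_j,\psi'_j\rangle+O(h).$$
Summing, and using (12) and Gårding's inequality, we get $\|\tilde T(z)\|\le1+o(1)$ uniformly on $\operatorname{Re}z=0$. Since $T=\mathsf C^*\tilde T(0)\mathsf C+O(h)$, Lemma 2.3(b) applied to $\mathsf C$ gives
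$$\lim\big|[T](g,g)-[\tilde T(0)](\tilde g,\tilde g)\big|\le C_\delta. \tag{16}$$

*Step 4: interpolation.* Consider, in the strip $-\frac12\le\operatorname{Re}z\le1-\delta$, the bounded holomorphic function
$$G(z)=\lim\int\tilde T(z)\big(\tilde g|\tilde g|^{-z}\big)\,\overline{\tilde g}\,|\tilde g|^z .$$
We have $\sum\pi_\omega^{1-\delta}\le C_\delta N^{2\delta t}$. By (8), (15) and Step 3,
$$|G(z)|\le\begin{cases}C_\delta e^{Ct}&\text{if }\operatorname{Re}z=-\frac12,\\ \mu(\mathcal R)+2\delta&\text{if }\operatorname{Re}z=0,\\ C_\delta e^{-t/2+C\delta t}&\text{if }\operatorname{Re}z=1-\delta.\end{cases}$$
For $t$ large, the three lines theorem gives $|G|\le C$ on $|z|\le2/t$, hence $|G''|\le Ct^2$ on $|z|\le1/t$. It also gives
$$|G(\sqrt\delta/t)|\le\mu(\mathcal R)\big(1-\tfrac12\sqrt\delta\big)+C\delta .$$
On the other hand, $G(0)=\int a\,d\mu\ge\mu(\mathcal R)-C\delta$. By Taylor's formula,
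$$\operatorname{Re}G'(0)\le-\tfrac t2\mu(\mathcal R)+Ct\sqrt\delta. \tag{17}$$

Differentiating directly, we find
$$G'(0)=\lim[\tilde T(0)](\tilde g,\tilde g)+\sum_\omega\log\pi_\omega\int a_\omega\,d\mu .$$
In the last sum, $\mathcal R$ contributes at least $-\mathcal H_t$, and its complement contributes at least $-2\delta t\log N$. With (14), (16) and (17), this yields
$$t\int_{\mathcal R}F\,d\mu\le\mathcal H_t-\tfrac t2\mu(\mathcal R)+Ct\sqrt\delta+C_\delta .$$
Divide by $t$, let $t\to\infty$, and then let $\delta\to0$. ∎

### 3.5. Contribution of the diagonals and end of the proof

**Proposition 3.6.** *Outside $\mathcal R$, the measure $\mu$ is a countable sum of multiples of arclength on one-sided cycles, and*
$$\int_{S^*X_0\setminus\mathcal R}F\,d\mu=-\tfrac12\big(1-\mu(\mathcal R)\big).$$

Adding this to Proposition 3.5 and using (11), we obtain
$$0\le h(\mu|_{\mathcal R},\mathcal Q)-\tfrac12, \tag{18}$$
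which completes the proof of Theorem 1. It remains to prove Proposition 3.6.

**Localization on a ray.** A *family of cutoffs* is a family $\beta_\epsilon\in C_c^\infty(\mathbb R^2;[0,1])$, equal to $1$ on $B(0,c\epsilon)$, supported in $B(0,C\epsilon)$, and whose derivatives of order $j$ are $O(\epsilon^{-j})$. For $\varphi\in\mathbb T_p$, define $B_\varphi:L^2(\mathbb T_p)\to L^2(\mathbb R)$ by
$$B_\varphi f(\theta)=\sum_\nu\beta_\epsilon(\theta,h\nu)\hat f(\nu)e^{i\nu(\varphi+\theta)} .$$
By Schur's test, $B_\varphi$ is admissible uniformly in $\epsilon$. From now on, $\lim$ and $o(1)$ refer to the limit $n\to\infty$ followed by $\epsilon\to0$, both along ultrafilters. Lemma 2.3(a)–(d) still applies. We put
$$e(T,g)=\lim\operatorname{Re}[T](g,Tg).$$

An admissible family is *negligible* if, for each $\epsilon$, it converges in $L^2$ operator norm to a compact operator. For example, $\Pi_\pm B_\varphi\Pi_\mp$ is negligible: it maps $e^{i\nu\theta}$ to a function that converges as $h\to0$ and has norm $O(\langle\nu\rangle^{-2})$. Since $B_\varphi\mathsf S=B_{\varphi+\pi}\Pi_++B_{\varphi-\pi}\Pi_-$, it follows that
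$$\Pi_\pm B_\varphi-B_\varphi\Pi_\pm\quad\text{and}\quad\Pi_\pm B_\varphi\mathsf S-\Pi_\pm B_{\varphi\pm\pi}\quad\text{are negligible.} \tag{19}$$
By Proposition 3.3, the sequences $f_p$, $B_\varphi f_p$ and $B_\varphi\mathsf Sf_p$ tend weakly to $0$ for each $\epsilon$. So do their images under fixed bounded operators. Negligible operators therefore send them to $o(1)$. This is how the vanishing of the small harmonics is used.

**Lemma 3.7.** *Let $T,T'$ be admissible and $g$ bounded.*

(a) *We have $e(T,g)=e(T',g)$ in each of the following two cases:*

- *$T-T'$ is a finite sum of products $B^*A$ of admissible operators with $Ag=o(1)$ and $BTg=o(1)$;*
- *$T-T'$ is negligible, and $g$ and $Tg$ tend weakly to $0$.*

(b) $e(T'T,g)=e(T',Tg)+\lim\operatorname{Re}\langle\Omega Tg-T\Omega g,\,T'^*T'Tg\rangle$.

(c) *The numbers*
$$m_\pm(p,\varphi)=\lim\|\Pi_\pm B_\varphi f_p\|^2,\qquad e_\pm(p,\varphi)=e(\Pi_\pm B_\varphi,f_p)$$
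*do not depend on the family of cutoffs.*

*Proof.* The first case of (a) follows from Lemma 2.3(c) and (d). For the second, approximate $K=T-T'$ in norm by $PKP$, where $P$ is a conditional expectation of finite rank. Apply Lemma 2.3(a) to $K-PKP$ and Lemma 2.3(d) to $PKP$. Formula (b) is an identity before the limit is taken.

For (c), changing the family changes $B_\varphi f_p$ by $o(1)$, by dominated convergence. This settles $m_\pm$. For $e_\pm$, it suffices to compare $\beta$ with a family $\tilde\beta$ supported where $\beta=1$. Put $A=\operatorname{Op}(\tilde\beta)$ and $g=\Pi_\pm B_\varphi f_p$. By (19), $A\Pi_\pm B_\varphi-\Pi_\pm\tilde B_\varphi$ is negligible, and $Ag=g+o(1)$. Also $A-A^*=O(h)$, and $\operatorname{Re}[T](g,g)=0$ for every self-adjoint $T$. So $e(A,g)=0$. Now apply (a) and (b). ∎

**Transport along a diagonal.** Let $\sigma$ go from $p$ to $q$, with length $\ell$. Develop it from the origin in the direction $\theta=0$. Let $\gamma$ be the translation of length $\ell$ along it, so that $\tan(\gamma\theta/2)=e^{-\ell}\tan(\theta/2)$.

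Let $B=B_{\varphi_\sigma}$ be defined with a family $\beta$, and $B'=B_{\varphi'_\sigma}$ with the family $\beta\circ\gamma$. Put
$$f_\sigma=Bf_p,\qquad f'_\sigma=B'\mathsf Sf_q .$$
By (7), (9) and (19),
$$f'_\sigma=U_\gamma f_\sigma+O_\epsilon(h),\qquad\Pi_\pm f'_\sigma=\Pi_\pm B_{\varphi'_\sigma\pm\pi}f_q+o(1). \tag{20}$$

The function
$$\ell+\log\gamma'(\theta)=\log\frac{1+\tan^2(\theta/2)}{1+e^{-2\ell}\tan^2(\theta/2)}$$
has a nondegenerate minimum, equal to $0$, at the origin. It is therefore the square of a local coordinate. So, on functions supported near $0$,
$$U_\gamma=U:=e^{ik\ell}V_1MV_2,\qquad M=e^{-ik\theta^2}. \tag{21}$$
Here each $V_j$ has the form $Vg=(\vartheta')^{1/2}g\circ\vartheta$, where $\vartheta$ is an increasing diffeomorphism of $\mathbb R$, independent of $n$, which fixes $0$ and is the identity outside a compact set.

The next lemma says that the wave does not change sides between two poles.

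**Lemma 3.8.** $\Pi_\pm f'_\sigma=U\Pi_\pm f_\sigma+o(1)$ *and* $e(\Pi_\pm,f'_\sigma)=e(\Pi_\pm,f_\sigma)$.

*Proof.* We use bounded functions of the generator of dilations. They are conserved at the poles and monotone along the diagonals. Monotone quantities of this type appear in scattering theory [19].

*Step 1: the monotone quantities.* Let $H=\Pi_+-\Pi_-$. Its kernel is $i/(\pi(\theta-\theta'))$. The change of variable $y=\theta^2$ gives an isometry $Z:L^2(\mathbb R)\to L^2(\mathbb R;\mathbb C^2)$,
$$Zg(y)=1_{y>0}\,(2\sqrt y)^{-1/2}\big(g(\sqrt y),g(-\sqrt y)\big).$$
For $|\operatorname{Re}z|<1$, put
$$H_z=Z^*|y|^{z/2}\operatorname{sgn}(D_y)|y|^{-z/2}Z,\qquad Y_z=|y|^{z/2}\,1_{[0,k]}(D_y)\,|y|^{-z/2}Z .$$
By the Hardy–Littlewood inequality, these operators are holomorphic in $z$ and locally bounded, uniformly in $k$. For imaginary $z$, the operator $H_z$ is a self-adjoint contraction, and it acts by the same Mellin convolution on both half-lines. It is thus a function of the generator of dilations, and it commutes with $H$.

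Since $\operatorname{sgn}(D_y)-\operatorname{sgn}(D_y-k)$ is twice the projection $1_{[0,k]}(D_y)$,
$$H_z-M^*H_zM=2Y_z^*Y_z,\qquad z\in i\mathbb R. \tag{22}$$
For $\theta=\varsigma\sqrt y$ and $\theta'=\varsigma'\sqrt{y'}$, with $\varsigma,\varsigma'=\pm1$, the kernel of $H$ in the variable $y$ is
$$\frac i{2\pi(y-y')}\Big(\varsigma\,(y/y')^{1/4}+\varsigma'(y'/y)^{1/4}\Big).$$
The same computation then gives, with constant matrices $L_1,L_2$,
$$H-M^*HM=Y_{-1/2}^*L_1Y_{1/2}+Y_{1/2}^*L_2Y_{-1/2}. \tag{23}$$
Transfer the target space of $Y_z$ unitarily to the variable $\operatorname{sgn}(y)|y|^{1/2}$. Then $Y_{\pm1/2}$ is admissible, since its $L^s$ bound is the Hardy–Littlewood inequality with $a=(s-1)/2$ or $a=-1/2$.

*Step 2: changes of variable.* Let $V$ be as in (21). Let $f$ be bounded, weakly null, and supported in $|\theta|\le C\epsilon$. The operator $V^*HV-H$ is Hilbert–Schmidt, hence negligible.

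For imaginary $z$, the kernel of $H_z$ on $\theta,\theta'>0$ is that of $H$ multiplied by $2\rho^{1/2+z}/(1+\rho)$, where $\rho=\theta/\theta'$. The negative half-line is symmetric. The change of variable multiplies $\rho$ by $1+O(\theta-\theta')$. So $V^*H_zV-H_z$ has a bounded kernel near the origin.

Finally, $\Omega Vf-V\Omega f=\frac12(\log\vartheta')Vf$, and both $f$ and $\Pi_\pm f$ concentrate at $\theta=0$. Hence $e(\Pi_\pm,Vf)=e(V^*\Pi_\pm V,f)$. With Lemma 3.7(a), these facts give
$$\Pi_\pm Vf=V\Pi_\pm f+o(1),\quad\langle H_zVf,Vf\rangle=\langle H_zf,f\rangle+o(1),\quad e(\Pi_\pm,Vf)=e(\Pi_\pm,f). \tag{24}$$

*Step 3: the balance law.* Fix $z\in i\mathbb R$ and put
$$\mathsf n_\pm(p,\varphi)=\lim\langle H_z\Pi_\pm B_\varphi f_p,\Pi_\pm B_\varphi f_p\rangle .$$
We have $|\mathsf n_\pm|\le m_\pm$. By Proposition 3.3 and (19), the numbers $m_\pm(p,\varphi)$ are summable. Each of them vanishes unless a diagonal leaves $p$ along $\varphi$ and a diagonal reaches $p$ along $\varphi\mp\pi$. Since $H_z$ commutes with $\Pi_\pm$, (20) gives
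$$\sum_\sigma\lim\langle H_zf_\sigma,f_\sigma\rangle=\sum_{p,\varphi,\pm}\mathsf n_\pm(p,\varphi)=\sum_\sigma\lim\langle H_zf'_\sigma,f'_\sigma\rangle .$$
Put $g=V_2f_\sigma$. By (21), (22) and (24), the term $\sigma$ on the left exceeds the term $\sigma$ on the right by $2\lim\|Y_zg\|^2$. All these differences must therefore vanish. So $Y_zg=o(1)$ for every $\sigma$ and every imaginary $z$.

*Step 4: conclusion.* For any bounded sequence $\psi$, the function $\lim\langle Y_zg,\psi\rangle$ is holomorphic and vanishes on $i\mathbb R$. So $Y_{\pm1/2}g=o(1)$, and (23) gives $HMg=MHg+o(1)$. With (24), this is the first assertion.

Since $H$ is unitary and commutes with $H_z$, we deduce from (22) that, for $z\in i\mathbb R$,
$$2\|Y_zHg\|^2=\langle H_zg,g\rangle-\langle H_zMg,Mg\rangle+o(1)=o(1).$$
As before, it follows that $Y_{\pm1/2}Hg=o(1)$. The first case of Lemma 3.7(a) now applies to (23). As $\Omega$ commutes with $M$,
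$$e(\Pi_\pm,Mg)=e(M^*\Pi_\pm M,g)=e(\Pi_\pm,g).$$
With (24), this is the second assertion. ∎

*Proof of Proposition 3.6.* By (20) and Lemma 3.8, the injective map
$$(p,\varphi_\sigma,\pm)\longmapsto(q,\varphi'_\sigma\pm\pi,\pm) \tag{25}$$
preserves $m_\pm$. These numbers are summable, so the orbits on which they are positive are finite cycles. Since $m_\sigma=m_+(p,\varphi_\sigma)+m_-(p,\varphi_\sigma)$, the first assertion follows.

For a diagonal $\sigma$, put
$$\xi_\sigma=U^*B'\mathsf S\Omega f_q-B\Omega f_p .$$
We apply (6) in the developed neighbourhood of $\sigma$, with $u'=E\psi$ and $a=\beta_\epsilon(\theta,\eta)\chi(b)$, where $\chi\ge0$ and $\int\chi=1$. Choose $\chi$ and $t$ so that $a$ is supported close to $p$, where $v=v_p$, and $a_t$ close to $q$, where $v=v_q$. By (9) and Lemma 2.1, for every bounded $\psi$ supported near $0$,
$$\langle\xi_\sigma,\psi\rangle=\langle\operatorname{Op}(\tilde a)w,E\psi\rangle+o(1).$$

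Here $0\le\tilde a\le1$ and $I\tilde a\le\ell_\sigma$. Above the support of $w$, the function $\tilde a$ tends to the indicator of $\sigma$ as $\epsilon\to0$. Along the tube, the semiclassical measure of $u-Ef_\sigma$ is $(1-\beta_\epsilon)^2\mu$, and its mass on the support of $\tilde a$ tends to $0$. Let $\mu_w$ be the semiclassical measure of $w$, which is finite. Taking first $\psi=f_\sigma$, and then using the Cauchy–Schwarz inequality for arbitrary $\psi$, we get
$$\lim\operatorname{Re}\langle\xi_\sigma,f_\sigma\rangle=\int_\sigma F\,d\mu,\qquad\lim\|\xi_\sigma\|^2\le\ell_\sigma\,\mu_w(\sigma). \tag{26}$$

By (19) and Lemma 3.7,
$$e_\pm(p,\varphi_\sigma)=e(\Pi_\pm,f_\sigma)+\lim\operatorname{Re}\langle\Omega f_\sigma-B\Omega f_p,\Pi_\pm f_\sigma\rangle,$$
$$e_\pm(q,\varphi'_\sigma\pm\pi)=e(\Pi_\pm,f'_\sigma)+\lim\operatorname{Re}\langle\Omega f'_\sigma-B'\mathsf S\Omega f_q,\Pi_\pm f'_\sigma\rangle .$$
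In both scalar products the first vector is bounded, by Lemma 2.3(b). Since $\gamma'(0)=e^{-\ell_\sigma}$, (20) and Lemma 2.3(e) give
$$U^*\Omega f'_\sigma=\Omega f_\sigma-\tfrac12\ell_\sigma f_\sigma+o(1).$$
Subtract the two formulas and use Lemma 3.8:
$$e_\pm(p,\varphi_\sigma)-e_\pm(q,\varphi'_\sigma\pm\pi)=\tfrac12\ell_\sigma m_\pm(p,\varphi_\sigma)+\lim\operatorname{Re}\langle\xi_\sigma,\Pi_\pm f_\sigma\rangle .$$

By (26), the last term is bounded by $(\ell_\sigma m_\sigma\,\mu_w(\sigma))^{1/2}$. So the right side is absolutely summable over $(\sigma,\pm)$, and it vanishes when $m_\pm(p,\varphi_\sigma)=0$. The left side sums to zero over each cycle of (25). Summing over all $(\sigma,\pm)$ and using (26), we find
$$0=\tfrac12\sum_\sigma\ell_\sigma m_\sigma+\sum_\sigma\int_\sigma F\,d\mu .$$
By Proposition 3.1, this is the second assertion. ∎

## 4. A variant of Theorem 1: polygons

Let $\mathcal D\subset\mathbb H$ be a compact polygon, convex or not, with arbitrary angles. On each side we impose either the Dirichlet or the Neumann condition. Let $\mathcal R_{\mathcal D}$ be the set of unit vectors whose billiard trajectory never meets a vertex.

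**Theorem 2.** *Let $\mu$ be a semiclassical measure of normalized eigenfunctions of $\mathcal D$. Its restriction to $\mathcal R_{\mathcal D}$ is invariant under the billiard flow and has entropy at least $1/2$. Moreover there is $c>0$, depending only on $\mathcal D$, such that*
$$\mu(\mathcal R_{\mathcal D}\setminus\mathcal Z)\ge c$$
*for every countable union $\mathcal Z$ of trajectories. In particular, no sequence of eigenfunctions concentrates entirely on a countable union of periodic orbits, diagonals and sides.*

*Proof.* Take four copies of $\mathcal D$, indexed by $(\varsigma_1,\varsigma_2)\in\{\pm1\}^2$. Glue them along the Dirichlet sides by changing $\varsigma_1$, and along the Neumann sides by changing $\varsigma_2$. This gives a surface $X$ as in Section 2. It may be disconnected, which plays no role in the proof of Theorem 1.

An eigenfunction $u$ of $\mathcal D$ extends to the normalized eigenfunction $\frac12\varsigma_1u$ of $X$. The folding map sends its semiclassical measure on $\mathcal R$ to $\mu|_{\mathcal R_{\mathcal D}}$. This map intertwines the two flows and has at most four points in each fibre, so it preserves entropy. The first assertion thus follows from Theorem 1.

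Lift $\mathcal Z$ to $X$. A finite invariant measure on a countable union of complete trajectories is carried by the periodic ones, and has entropy zero. So (18) gives
$$\tfrac12\le h(\mu|_{\mathcal R\setminus\mathcal Z},\mathcal Q)\le\mu(\mathcal R\setminus\mathcal Z)\log N,$$
and we can take $c=1/(2\log N)$. ∎

**Remark 4.1.** As in the smooth case, the entropy bound allows a periodic orbit or a one-sided cycle to carry part of the mass. We do not address the analogue of the full support theorem of [9].
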